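\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}
\newtheorem*{subject}{2020 Mathematics Subject Classification}
\newtheorem*{keywords}{Keywords}

\title{Degree and class of plane models of a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The class of a plane curve is the degree of its dual curve. We prove
that a general complex curve of genus $g\geq 3$ is birational to a
plane curve of degree $d$ and class $c$ if and only if
$c\leq 2d+2g-2$, $d\leq 2c+2g-2$ and $c+d\geq 4g+4$. In genus 2 there
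are two exceptions, up to duality. As a consequence, for $g\geq 3$ we
find a family of plane curves with nodes and cusps having the expected
number of moduli whenever the Pl\"ucker characters are non-negative
and the number of cusps is at most $3d-12$.
\end{abstract}

\begin{subject}
14H10; 14H50; 14H51
\end{subject}

\begin{keywords}
plane curve, dual curve, cusp, Brill--Noether theory, number of moduli
\end{keywords}

\section{Introduction}\label{section1}

Let $X$ be a smooth irreducible complex projective curve of genus
$g\geq 2$. A plane model of $X$ is a curve $C\subset \mathbb{P}^2$
whose normalization is $X$. The dual curve of $C$ is a second plane
model of $X$, and its degree $c$ is the class of $C$. If $C$ has degree
$d$ then, by Pl\"ucker's formulas, it has $\kappa=2d+2g-2-c$ cusps and
$\iota=2c+2g-2-d$ flexes, counted with multiplicities. The
Brill--Noether theorem tells which degrees occur when $X$ has general
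moduli: the number $\rho=3d-2g-6$ has to be non-negative. In that case
a general net of degree $d$ gives a model with only nodes
\cite{EH83}, so its class is as large as possible. This leaves the
following question.

\begin{problem}
For which pairs $(d,c)$ does a general curve of genus $g$ have a plane
model of degree $d$ and class $c$? In other words, how many cusps can a
plane curve of degree $d$ with general moduli have?
\end{problem}

A cusp at an unassigned point of $X$ should impose one condition on a
net, so one expects the bound $\kappa\leq\rho$. Its necessity follows
from the normal sheaf method of Arbarello and Cornalba \cite{AC}, see
also \cite{Ga1}. The difficulty is existence. A cusp at an assigned
general point imposes two conditions, so the pointed Brill--Noether
theorem of Eisenbud and Harris \cite{EH87} only concerns the range
$2\kappa\leq\rho$. Ramification at unassigned points is studied by
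Farkas \cite{Fa}, who has an existence theorem under additional
hypotheses, and for one such point by Farkas and Tarasca \cite{FT}.

In Theorem \ref{Main} we solve the problem in every genus $g\geq 2$.
For $g\geq 3$ a model exists if and only if
\begin{equation}\label{conditions}
c\leq 2d+2g-2,\qquad d\leq 2c+2g-2,\qquad c+d\geq 4g+4 .
\end{equation}
These inequalities say that $\kappa\geq 0$, $\iota\geq 0$ and
$\kappa\leq\rho$. The model can be chosen such that both it and its
dual have only nodes and ordinary cusps. For $g=2$ the same holds with
the exception of $\{d,c\}=\{4,8\}$ and $\{d,c\}=\{5,7\}$. For example,
a general curve of genus $g$ has a model of degree and class $2g+2$,
with $4g$ cusps and $4g$ flexes.

The problem is part of the question of the number of moduli of a family
of plane curves with nodes and cusps, that is, the dimension of its
image in the moduli space $M_g$. The expected number is
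$\min\{3g-3,\,3g-3+\rho-\kappa\}$. Sernesi \cite{Se} proved that it is
attained for $\kappa=0$. Galati \cite{Ga1} constructed families
attaining it with a restricted number of cusps, mainly for
$\rho\leq 0$, and in \cite{Ga2} she treated sextics with six cusps. In
Theorem \ref{Moduli} we prove that it is attained for all $g\geq 3$ and
all $\kappa\leq 3d-12$, under the sole assumption that Pl\"ucker's
formulas give non-negative numbers of nodes, cusps, bitangents and
flexes. For comparison, $\kappa<3d$ is the classical range in which
these families are known to be smooth of the expected dimension.

The proof is an induction on the genus. Smoothing a cusp raises the
genus by one, and the stable limits of such smoothings are the curves
obtained by attaching an elliptic tail to $X$ at the cusp. This
preserves general moduli if the cusp moves on the fixed curve $X$. In
the extremal case $\kappa=\rho$ nothing moves on $X$. We therefore first
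deform a cusp of the dual curve into a node. On the curve itself this
replaces a flex by two nearby cusps, and these do move (Proposition
\ref{Moving}). The two operations together add $1$ to $g$ and $4$ to
$c+d$, so they preserve the extremal case. The induction starts from
elliptic curves of degree 4 and 5 (Proposition \ref{GenusOne}).

Several of the tools are classical. The use of both a curve and its
dual to produce given Pl\"ucker characters goes back to Lefschetz
\cite{Le}. Induction on the genus by smoothing singular curves is the
method of \cite{Se}, and cusps are smoothed in order to control moduli
in \cite{EH83} and \cite{Ga2}. Lemma \ref{Normal} is a simple case of
results on equiclassical families due to Diaz and Harris \cite{DH} and
Shustin \cite{Sh}.

\section{Preliminaries and notations}\label{section2}

We work over $\mathbb{C}$. Unless stated otherwise, a plane curve is
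reduced, irreducible and not a line. It has \emph{type} $(g,d,c)$ if its
geometric genus is $g$, its degree is $d$ and its class is $c$.

Let $f:X\rightarrow\mathbb{P}^2$ be the normalization of a plane curve
$C$. At a point of $X$ the linear forms vanish to three orders
$0<a<a+b$. The point is an \emph{ordinary cusp} if $(a,b)=(2,1)$ and an
\emph{ordinary flex} if $(a,b)=(1,2)$. The Wronskian of $f$ vanishes to
order $2a+b-3$, so the ordinary flexes are its simple zeros. The dual
curve has the same normalization, with $a$ and $b$ interchanged at each
point, and it has type $(g,c,d)$.

To any triple of integers $(g,d,c)$ we attach the numbers
\begin{align*}
\kappa&=2d+2g-2-c, & \delta&=\tfrac12(d-1)(d-2)-g-\kappa,\\
\iota&=2c+2g-2-d, & \delta^*&=\tfrac12(c-1)(c-2)-g-\iota,
\end{align*}
and the \emph{excess} $e=c+d-4g-4$. One has
\begin{equation}\label{relations}
e=\rho-\kappa,\qquad \kappa+\iota=8g+e,\qquad \iota-\kappa=3(c-d).
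\end{equation}
For a curve of type $(g,d,c)$, Pl\"ucker's formulas state that
$\kappa=\sum(a-1)$ and $\iota=\sum(b-1)$, the sums being taken over the
points of $X$.

We write $\Sigma(g,d,c)$ for the variety of plane curves of type
$(g,d,c)$ whose only singular points are nodes and ordinary cusps. Such
a curve has $\delta$ nodes and $\kappa$ cusps.

Let $C$ be a reduced, possibly reducible, plane curve of degree $d$ and
let $Z\subset C$ be the subscheme defined by the Jacobian ideal. We call
$C$ \emph{regular} if $H^1(\mathbb{P}^2,\mathcal{I}_Z(d))=0$. In that
case the germ of $|\mathcal{O}_{\mathbb{P}^2}(d)|$ at $C$ maps
submersively to the product of the miniversal deformation spaces of the
singular points. We use this as follows. Prescribe a deformation of each
singular point over a smooth base. Taking a fibered product, we obtain a
deformation of $C$ over a smooth germ $S$ and a submersion from $S$ to
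the product of these bases, such that near each singular point the
family has the prescribed equation in suitable local coordinates. If the
prescribed deformation is trivial we say that the singular point is
\emph{kept}. The family is a product near such a point, so its fibers
can be normalized there simultaneously.

The first lemma is classical, see \cite[Chapter VIII]{Za}.

\begin{lemma}\label{Regular}
If $c+d\geq 2g-1$ then each $C\in\Sigma(g,d,c)$ is regular, and
$\Sigma(g,d,c)$ is smooth of dimension $c+d-g+1$ at $C$.
\end{lemma}

\begin{proof}
The ideal of $Z$ in $C$ is the maximal ideal at a node, and it is
$t^3\mathbb{C}\{t\}$ at a cusp with local parameter $t$. Hence
$\mathcal{I}_{Z,C}(d)$ is the direct image of a line bundle of degree
$d^2-2\delta-3\kappa=c+d$ on the normalization. This bundle is
non-special, and the exact sequence
$0\rightarrow\mathcal{O}_{\mathbb{P}^2}\rightarrow\mathcal{I}_Z(d)
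\rightarrow\mathcal{I}_{Z,C}(d)\rightarrow 0$ shows that $C$ is regular.
The dimension is $\frac12d(d+3)-\delta-2\kappa=c+d-g+1$.
\end{proof}

For an arbitrary plane curve of type $(g,d,c)$, let $N$ be the quotient
of $f^*T_{\mathbb{P}^2}/T_X$ by its torsion. It is a line bundle on $X$
of degree $3d+2g-2-\kappa=c+d$.

\begin{lemma}\label{Normal}
Let $W\subset|\mathcal{O}_{\mathbb{P}^2}(d)|$ be an irreducible locally
closed set of curves of type $(g,d,c)$ and let $C$ be a general member.
\begin{enumerate}
\item One has $\dim W\leq h^0(X,N)$.
\item If $c+d\geq 2g+3$ and $\dim W=c+d-g+1$ then $C\in\Sigma(g,d,c)$
and all flexes of $C$ are ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
After shrinking $W$ and making an \'etale base change, we may assume
that $W$ is smooth and that the normalizations form a smooth family. We
may also assume that the points lying over singular points or having
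$(a,b)\neq(1,1)$ form disjoint sections, that $(a,b)$ is constant along
each of them, and that two of them have the same image (resp.\ the same
tangent line) either everywhere or nowhere.

Differentiating the family of maps along a tangent vector to $W$ at $C$
gives a section $\sigma$ of $N$. If $\sigma=0$ then the first order
motion is tangent to $C$, so the derivative of the equation of $C$
vanishes on $C$ and the tangent vector is zero. This proves (1).

Under the assumptions of (2) we have $h^0(N)=\dim W$, so each section of
$N$ arises in this way. Choose affine coordinates $(u,v)$ such that the
images of the distinguished points are finite and their tangent lines
are not vertical. Near such a point the family of maps can be written as
\[
u=u_0+t^a,\qquad v=v_0+p\,t^a+O(t^{a+b}),
\]
where $u_0$, $v_0$, $p$ are functions on $W$. Writing a dot for the
derivative along the tangent vector we find
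\[
\sigma=\dot v-\frac{dv}{du}\,\dot u
=\dot v_0-\frac{dv}{du}\,\dot u_0+\dot p\,t^a+O(t^{a+b}).
\]
So $\sigma$ modulo $t^a$ depends linearly on the two numbers
$\dot u_0,\dot v_0$, and $\sigma$ modulo $t^{a+b}$ depends linearly on
the three numbers $\dot u_0,\dot v_0,\dot p$. On the other hand
$\deg N\geq 2g+3$, so $H^0(N)\rightarrow H^0(N|_D)$ is surjective for
each effective divisor $D$ of degree at most 4. Therefore the sum of the
numbers $a$ over all branches through a point is at most 2, and the sum
of the numbers $a+b$ over all branches with a given center and tangent
line is at most 3. This leaves only nodes, ordinary cusps and ordinary
flexes.
\end{proof}

\begin{definition}
Assume $c+d\geq 2g-1$ and $2g-2+k+l>0$. We denote by
$M(g,d,c;k,l)\subset M_{g,k+l}$ the set of pointed curves having a plane
model in $\Sigma(g,d,c)$ for which the first $k$ marked points are cusps
and the other $l$ are ordinary flexes. Its dimension is denoted by
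$\mu(g,d,c;k,l)$, with the value $-\infty$ for the empty set. If $k=l=0$
we write $M(g,d,c)$ and $\mu(g,d,c)$.
\end{definition}

Over $\Sigma(g,d,c)$ the cusps and the simple zeros of the Wronskian
deform uniquely. So the marked models form a variety
$\widetilde{\Sigma}$ which is \'etale over $\Sigma(g,d,c)$. Its image
$M(g,d,c;k,l)$ is constructible.

\begin{lemma}\label{Duality}
Assume $c+d\geq 2g+3$. The dual of a general member of any component of
$\Sigma(g,d,c)$ belongs to $\Sigma(g,c,d)$, and
\[
\mu(g,d,c;k,l)=\mu(g,c,d;l,k).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Regular} and biduality, the duals of the members of a
component form an irreducible family of type $(g,c,d)$ and of dimension
$c+d-g+1$. Lemma \ref{Normal} gives the first claim. It follows that on
a dense open subset of $\widetilde{\Sigma}$ the dual curve is again a
marked model, with cusps and flexes interchanged. This gives one
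inequality, and the other one follows by symmetry.
\end{proof}

\begin{lemma}\label{Smoothing}
Assume $g\geq 1$ and $c+d\geq 2g-1$.
\begin{enumerate}
\item One has $\mu(g+1,d,c+3;k,l)\geq\mu(g,d,c;k+1,l)+2$.
\item If $g\geq 2$ and $\delta\geq 1$ then
$\mu(g+1,d,c+2)\geq\mu(g,d,c)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=k+l$ and let $Y$ be the closure of $M(g+1,d,c+3;k,l)$ in
$\overline{M}_{g+1,n}$. Take a point of $M(g,d,c;k+1,l)$, with
underlying curve $X$, model $C$ and first marked point $q$. Let $E$ be
any smooth cubic $y^2=x^3+\alpha x+\beta$. By Lemma \ref{Regular} there
is a one-parameter deformation $C_s$ of $C$ with local equation
\[
y^2=x^3+\alpha s^4x+\beta s^6
\]
at the cusp $q$, all other singular points being kept. Normalize the
fibers at the kept points. For small $s\neq 0$ the result is a smooth
connected curve of genus $g+1$, and $C_s$ has $\delta$ nodes and
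$\kappa-1$ cusps. Hence $C_s\in\Sigma(g+1,d,c+3)$. The other $n$ marked
points extend to cusps and ordinary flexes of $C_s$. Blowing up with
weights $(2,3,1)$ for $(x,y,s)$ shows that the stable limit at $s=0$ is
$X$ with $E$ attached at $q$ (compare \cite[Section 3.C]{HM}).

The gluing map
$\overline{M}_{g,n+1}\times\overline{M}_{1,1}\rightarrow
\overline{M}_{g+1,n}$ is finite. So $Y$ meets the boundary in a set of
dimension at least $\mu(g,d,c;k+1,l)+1$. No component of $Y$ is
contained in the boundary, and (1) follows.

For (2) we smooth one node and keep the other singular points. This
gives curves in $\Sigma(g+1,d,c+2)$, and the stable limit is $X$ with
two points identified. As $X$ runs through $M(g,d,c)$, these limits form
a subset of the boundary of dimension at least $\mu(g,d,c)$. We conclude
as before.
\end{proof}

Note that $\dim M_{g,n+1}+2=\dim M_{g+1,n}$. So by (1), if
$M(g,d,c;k+1,l)$ is dense then $M(g+1,d,c+3;k,l)$ is dense.

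\section{Existence of plane models of given degree and
class}\label{section3}

\begin{theorem}\label{Main}
Let $g\geq 2$, $d$ and $c$ be integers. A general curve of genus $g$ has
a plane model of degree $d$ and class $c$ if and only if the
inequalities \eqref{conditions} hold and, in case $g=2$, the set
$\{d,c\}$ is different from $\{4,8\}$ and $\{5,7\}$. The model can then
be chosen such that both it and its dual have only nodes and ordinary
cusps.
\end{theorem}

We deduce the theorem from two propositions. The first one provides the
moving point needed to apply Lemma \ref{Smoothing}, and the second one
starts the induction.

\begin{proposition}\label{Moving}
Assume $g\geq 2$, $c+d\geq 2g+3$ and $\mu(g,d,c)=3g-3$.
\begin{enumerate}
\item If $\kappa\geq 1$ then $\mu(g,d,c+1;0,1)=3g-2$, and hence
$\mu(g,d,c+1)=3g-3$.
\item If $\iota\geq 1$ then $\mu(g+1,d+1,c+3)=3g$.
\end{enumerate}
\end{proposition}

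\begin{proposition}\label{GenusOne}
For $(d,c)=(6,4)$ and for $(d,c)=(5,5)$ one has
\[
\mu(1,d,c;2,0)=\mu(1,d,c;1,1)=2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume a general curve has such a model. The first two inequalities hold
because $\kappa\geq 0$ and $\iota\geq 0$. A plane curve of genus at
least 2 has a finite stabilizer in $\mathrm{PGL}_3$, so the
constructible set of plane curves of type $(g,d,c)$ has dimension at
least $3g-3+8$. By Lemma \ref{Normal} one of them has
$h^0(N)\geq 3g+5$. A special line bundle has at most $g$ independent
sections, so $N$ is non-special and $c+d-g+1\geq 3g+5$. This is the
third inequality. Finally, $\kappa=\sum(a-1)$ is at most the difference
between the arithmetic and the geometric genus. This excludes the types
$(2,4,8)$ and $(2,5,7)$, which have $\kappa=2$ and $\kappa=5$, and hence
also their duals.

Conversely, assume $\kappa,\iota,e\geq 0$ and that the type is not one
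of the exceptions. We prove that $\mu(g,d,c)=3g-3$; the last claim of
the theorem then follows from Lemma \ref{Duality}. By the same lemma we
may assume $d\leq c$ at each step. Then \eqref{relations} gives
$\iota\geq 4g$.

We begin with some types of genus 2 and 3. Proposition \ref{GenusOne}
and Lemma \ref{Smoothing} give
\[
\mu(2,5,8;1,0)=\mu(2,5,8;0,1)=\mu(2,6,7;1,0)=\mu(2,6,7;0,1)=4 .
\]
By duality we also have $\mu(2,8,5;1,0)=\mu(2,7,6;1,0)=4$. Applying
Lemma \ref{Smoothing} once more we obtain
\begin{equation}\label{genus3}
\mu(3,5,11)=\mu(3,6,10)=\mu(3,7,9)=\mu(3,8,8)=6 .
\end{equation}
Smooth cubics show that $\mu(1,3,6;0,1)=1$, hence $\mu(1,6,3;1,0)=1$.
Proposition \ref{GenusOne} and duality show that $\mu(1,4,6;1,0)=1$. So
Lemma \ref{Smoothing} gives $\mu(2,6,6)=\mu(2,4,9)=3$. Together with the
types $(2,5,8)$ and $(2,6,7)$, this settles all cases with $g=2$ and
$e\leq 1$.

Next let $g\geq 3$ and $e=0$. We use induction on $g$. If $\kappa=0$
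then $\rho=0$, and a general curve has a nodal plane model of degree $d$
by \cite{EH83}. So assume $\kappa\geq 1$. For $g=3$ the possible types
are those in \eqref{genus3}. For $g\geq 4$ the triple $(g-1,d-1,c-3)$
has excess $0$, and its numbers of cusps and flexes are $\kappa-1\geq 0$
and $\iota-7\geq 1$. The induction hypothesis applies to it, and
Proposition \ref{Moving}(2) gives $\mu(g,d,c)=3g-3$.

There remain the cases $g\geq 3$, $e\geq 1$ and $g=2$, $e\geq 2$. Here
we use induction on $e$. The triple $(g,d,c-1)$ has excess $e-1$ and is
not an exception. Its numbers of cusps and flexes are $\kappa+1\geq 1$
and $\iota-2\geq 0$. Proposition \ref{Moving}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Moving}]
Some component of $\Sigma(g,d,c)$ dominates $M_g$. On a dense open
subset of it, the Kodaira--Spencer map of the family of normalizations
is surjective. A general curve $X$ of genus $g$ has a model $C$ in this
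subset. Let $q\in X$ be a cusp of $C$.

By Lemma \ref{Regular} there is a deformation of $C$ over a smooth germ
$S$, with a submersion $s:S\rightarrow\mathbb{C}$, which has the local
equation
\[
y^2=x^2(x+s)
\]
at this cusp and keeps the other singular points. The hypersurface $s=0$
is the germ of $\Sigma(g,d,c)$ at $C$. For $s\neq 0$ the cusp is
replaced by a node, so the curve belongs to $\Sigma(g,d,c+1)$. The
normalizations form a smooth family over $S$, given near $q$ by
\[
x=t^2-s,\qquad y=t^3-st .
\]
The classifying map from $S$ to the deformation space of $X$ is already
a submersion on the hypersurface $s=0$. Hence its fiber through the
origin contains an arc parameterized by $s$. Along this arc we obtain a
holomorphic family of maps $f_s:X\rightarrow\mathbb{P}^2$ from the fixed
curve $X$.

We now locate the flexes of $f_s$ near $q$. Affine coordinates $(u,v)$
of the plane are related to $(x,y)$ by a local biholomorphism depending
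on $s$. Let $J$ be its Jacobian determinant. With primes denoting
derivatives with respect to $t$, the Wronskian $u'v''-u''v'$ is the sum
of $J\cdot(x'y''-x''y')$ and a cubic form in $x',y'$ with holomorphic
coefficients. Since $x'=2t$ and $y'=3t^2-s$ we find
\[
u'v''-u''v'=J\cdot(6t^2+2s)+O\big((|t|+|s|)^3\big).
\]
Its zero locus is a smooth curve $s=-3t^2+O(t^3)$. So for small
$s\neq 0$ the map $f_s$ has two distinct ordinary flexes, and both tend
to $q$ as $s$ tends to $0$. At least one of them differs from $q$.
Therefore infinitely many points of $X$ are ordinary flexes of models in
$\Sigma(g,d,c+1)$. This means that $M(g,d,c+1;0,1)$ has an infinite
fiber over a general point of $M_g$, which proves (1).

If $\iota\geq 1$ then by Lemma \ref{Duality} we can apply (1) to the
dual type $(g,c,d)$. This gives $\mu(g,c,d+1;0,1)=3g-2$, hence
$\mu(g,d+1,c;1,0)=3g-2$. Now (2) follows from Lemma \ref{Smoothing}.
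\end{proof}

\begin{proof}[Proof of Proposition \ref{GenusOne}]
The proof has three parts. In the first two we mark two cusps, and in
the third one we replace a cusp by a flex.

\medskip\noindent\emph{First part: $\mu(1,6,4;2,0)=2$.}
By duality it is enough to prove $\mu(1,4,6;0,2)=2$. Let $E$ be any
elliptic curve $y^2=F(x)$, with $F$ a monic cubic polynomial and with
origin $o$ at infinity. Let $\xi_0$ be a zero of $F'$, so that
$F(\xi_0)\neq 0$. For $\xi$ close to $\xi_0$ consider the net
\[
V_\xi=\big\langle\, 2F(\xi)+F'(\xi)(x-\xi),\ y,\ (x-\xi)^2\,\big\rangle
\subset H^0(E,\mathcal{O}_E(4o)).
\]
It has no base points. At each of the two points with $x=\xi$, the
function $y$ agrees to first order with a multiple of the first
generator, so $a=2$. For $\xi=\xi_0$ the coefficient of $(x-\xi)^3$ in
the expansion of $y$ is $1/(2y)\neq 0$. Hence both points have
$(a,b)=(2,1)$ for all $\xi$ close to $\xi_0$. A double cover of a conic
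has no such point, so $V_\xi$ maps $E$ birationally onto a quartic. By
the genus formula the two cusps are its only singular points, and the
quartic belongs to $\Sigma(1,4,6)$.

The vanishing orders of $V_{\xi_0}$ at $o$ are $0,1,4$, so its Wronskian
has a double zero there. For $\xi\neq\xi_0$ they are $0,1,2$. The net is
invariant under $y\mapsto -y$. Hence for $\xi\neq\xi_0$ the double zero
splits into two simple zeros $r$ and $-r$, with $r\neq o$ tending to $o$
as $\xi$ tends to $\xi_0$. The difference $2r$ of these two ordinary
flexes takes infinitely many values. Since $E$ is arbitrary we obtain
$\mu(1,4,6;0,2)=2$.

\medskip\noindent\emph{Second part: $\mu(1,5,5;2,0)=2$.}
Let $Q$ be the dual of a nodal cubic. It is a rational quartic with
three ordinary cusps, and it has a bitangent line $T$. The quintic
$C_0=Q\cup T$ has three cusps and two tacnodes.

We check that $C_0$ is regular. At a tacnode choose coordinates such
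that $T$ is $y=0$ and $Q$ is $y=x^2$. There the ideal of $Z$ is
$(2y-x^2,xy)$. So $Z\cap T$ has length 4, and the residual scheme $Z'$
consists of the Jacobian subscheme of $Q$ and the two points of
tangency. We have an exact sequence
\[
0\rightarrow\mathcal{I}_{Z'}(4)\rightarrow\mathcal{I}_Z(5)
\rightarrow\mathcal{O}_T(1)\rightarrow 0 .
\]
The sheaf $\mathcal{I}_{Z',Q}(4)$ is the direct image of a line bundle
of degree $16-9-2=5$ on $\mathbb{P}^1$. As in Lemma \ref{Regular} we get
$H^1(\mathcal{I}_{Z'}(4))=0$, and hence $H^1(\mathcal{I}_Z(5))=0$.

Therefore $C_0$ has a deformation over a small connected manifold $S$,
with a submersion $(t_1,t_2):S\rightarrow\mathbb{C}^2$, which keeps the
three cusps and has the local equation $y^2=x^3(x-t_i)$ at the $i$-th
tacnode. Normalize the three cusps, and near the $i$-th tacnode replace
the family by
\[
w^2=x(x-t_i),\qquad y=xw .
\]
We obtain a flat family of connected nodal curves of arithmetic genus 1.
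Its central fiber consists of two smooth rational curves meeting in two
nodes, and the $i$-th node is smoothed exactly when $t_i\neq 0$. For
$t_1t_2\neq 0$ the fiber is the normalization of an irreducible quintic
with five ordinary cusps, that is, of a member of $\Sigma(1,5,5)$.

Let $q_1$ be the section given by one of the cusps of $Q$, and let $q_2$
be the section $x=w=0$ at the first tacnode. Stabilize the family with
respect to $q_1$. Since $\overline{M}_{1,2}$ is the coarse moduli space
of the universal stable one-pointed curve of genus 1, the image of $q_2$
defines a holomorphic map $\varphi:S\rightarrow\overline{M}_{1,2}$. At
the origin we get a nodal cubic with $q_2$ at the node. For $t_2=0$ and
$t_1\neq 0$ we get a nodal cubic with $q_2$ at a smooth point. So
$\varphi$ maps the hypersurface $t_2=0$ into the boundary and is not
constant on it. The Zariski closure of $\varphi(S)$ is irreducible,
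contains a curve in the boundary and meets $M_{1,2}$. Hence it has
dimension 2. The dense subset $t_1t_2\neq 0$ of $S$ is mapped into
$M(1,5,5;2,0)$, so $\mu(1,5,5;2,0)=2$.

\medskip\noindent\emph{Third part: $\mu(1,d,c;1,1)=2$.}
By the first two parts and Lemma \ref{Normal}, a general two-pointed
curve $(E,q_1,q_2)$ has a model in $\Sigma(1,d,c)$ with cusps at $q_1$
and $q_2$ and with only ordinary flexes. Both types have $\iota>0$, so
the model has a flex $r$, and
\[
q_1-q_2=(q_1-r)-(q_2-r)
\]
in $\mathrm{Pic}^0(E)$. For a fixed general $E$ the left hand side takes
infinitely many values. Therefore the difference of a cusp and an
ordinary flex also takes infinitely many values.
\end{proof}

Since $\iota=3d+6g-6-2\kappa$, Theorem \ref{Main} can be stated in terms
of cusps as follows.

\begin{corollary}\label{Cusps}
A general curve of genus $g\geq 3$ has a plane model of degree $d$ whose
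singular points are $\kappa$ ordinary cusps and some nodes if and only
if
\[
0\leq\kappa\leq\min\left\{3d-2g-6,\ \tfrac32(d+2g-2)\right\}.
\]
\end{corollary}

\section{The number of moduli of curves with nodes and
cusps}\label{section4}

We now also allow the excess to be negative.

\begin{theorem}\label{Moduli}
Let $(g,d,c)$ be a triple of positive integers with $g\geq 3$ such that
$\kappa$, $\iota$, $\delta$ and $\delta^*$ are non-negative and
$\kappa\leq 3d-12$. Then $\Sigma(g,d,c)$ has a component whose image in
$M_g$ has dimension
\[
\min\{3g-3,\ 3g-3+\rho-\kappa\}.
\]
\end{theorem}

\begin{proof}
Put $h=c+d-2g$. Then $h=3d-2-\kappa\geq 10$ and $e=h-2g-4$. By Lemma
\ref{Regular}, and because the orbits of $\mathrm{PGL}_3$ have dimension
8, we have
\[
\mu(g,d,c)\leq c+d-g-7=3g-3+e .
\]
For $e\geq 0$ the statement is contained in Theorem \ref{Main}. For
$e<0$ we prove $\mu(g,d,c)\geq 3g-3+e$ by induction on $-e$. In that
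case $g\geq 4$ and $\kappa+\iota=h+6g-4\geq 30$. The assumptions are
symmetric in $d$ and $c$, so by Lemma \ref{Duality} we may assume
$d\leq c$. Then $\iota\geq 15$.

Suppose $e=-1$. The triple $(g-1,d,c-3)$ has excess $0$, and its numbers
of cusps and flexes are $\kappa+1$ and $\iota-8$. Theorem \ref{Main}
gives $\mu(g-1,d,c-3;1,0)\geq 3g-6$, and Lemma \ref{Smoothing}(1) gives
$\mu(g,d,c)\geq 3g-4$.

Suppose $e\leq -2$ and put $c'=c-2$. The triple $(g-1,d,c')$ has excess
$e+2$ and the same value of $h$. Its numbers of cusps, flexes and nodes
are $\kappa$, $\iota-6$ and $\delta+1$. Since $d\leq c'+2$, its number
$\delta^*$ equals
\[
\tfrac12\left(c'^2-10c'+6+3h-d\right)\geq
\tfrac12\left(c'^2-11c'+34\right)>0 .
\]
So this triple satisfies the assumptions, and by induction
$\mu(g-1,d,c')=3g-4+e$. Lemma \ref{Smoothing}(2) now gives
$\mu(g,d,c)\geq 3g-3+e$.
\end{proof}

\begin{remark}
The assumption $\kappa\leq 3d-12$ is automatic for curves of genus
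$g\geq 3$ with general moduli, because then $\kappa\leq\rho=3d-2g-6$. In
the proof of Theorem \ref{Moduli} it ensures that the induction reaches
the case $e=0$ in genus at least 3. Lemma \ref{Regular} still applies
for $3d-11\leq\kappa\leq 3d-1$, but for those values we have not
determined the number of moduli.
\end{remark}

\end{document}
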